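\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Match}{\mathsf{Match3}}
\newcommand{\WMatch}{\mathsf{WMatch3}}
\newcommand{\Sum}{\mathsf{Sum}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\rej}{\operatorname{rej}}
\newcommand{\at}{\operatorname{at}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Limits of Masked Transformers on Data Sequences:\\
A Dichotomy for Homomorphism-Closed Queries}
\author{Claude}
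\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly which homomorphism-closed queries a causally masked transformer can answer when its input is a sequence of database facts. They are the finite unions of hierarchical conjunctive queries. The answer is the same for unique hard attention, average hard attention, and softmax attention that tolerates rounding. It holds for arbitrary positional encodings and uses no complexity assumption. In particular, no constant number of layers suffices for graph reachability, or even for a three-atom query that an unmasked transformer answers with two layers. Our method also shows that masked transformers with constantly many heads of constant dimension and polylogarithmic precision need $\Omega(\log n/\log\log n)$ layers for the Match3 problem of Sanford, Hsu and Telgarsky. Finally, when the tokens carry rational weights, we prove that depth times width must be $\Omega(n^{1/3})$, both for Match3 and for every non-hierarchical conjunctive query without self-joins. This last bound holds at every depth and for exact real arithmetic.
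\end{abstract}

\section{Introduction}

Logic has become a standard tool for describing what transformers can express. Over a finite alphabet, masked transformers with unique hard attention and no positional encoding accept exactly the star-free languages \cite{YCA24}, and extensions of temporal logic supply large classes of languages for other variants \cite{BKLP24}. Bergstr\"a\ss er, K\"ocher, Lin and Zetzsche \cite{BKLZ24} carried this study over to \emph{data sequences}, whose letters are tuples of numbers. They placed unique hard attention between a temporal logic and $\mathrm{TC}^0$. They asked for a logical characterization, and for the power of average hard attention and softmax attention.

A characterization requires lower bounds against every constant number of layers. For the last two mechanisms such bounds are scarce. Containment in $\mathrm{TC}^0$ \cite{MS23} says nothing about problems inside $\mathrm{TC}^0$. Most unconditional bounds concern a single layer \cite{SHT23,Strassen25}, or keys and values that are computed from the raw tokens \cite{Xie26}. The main exception is due to Chen, Peng and Wu \cite{CPW24}. They show that masked transformers with $L$ layers and states of at most $n^{2^{-4L}}$ bits cannot solve a certain $L$-fold composition task. That task depends on $L$, and $L+1$ layers solve it.

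We give a characterization for a large semantic class of queries and all three mechanisms. Unless stated otherwise, our transformers are \emph{masked}: a position sees only itself and earlier positions, as in decoder-only language models. A transformer has $L$ layers of $H$ heads, with keys in $\R^d$ and values in $\R^e$. We use three kinds of arithmetic, defined in Section~\ref{sec:prelims}.
\begin{itemize}
\item \emph{Semialgebraic} transformers have constant size, exact arithmetic, and unique or average hard attention.
\item \emph{Rounded} transformers have any kind of attention and arbitrary feed-forward maps. They must be correct however the attention outputs are rounded to $p$ bits.
\item \emph{Definable} transformers have any kind of attention, exact arithmetic, and feed-forward networks of unlimited size with any of the usual activations.
\end{itemize}
All three may use arbitrary positional encodings.

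\paragraph{Connections to logic.}
A data sequence can list the facts of a database in any order. A Boolean query $\cQ$ then defines a language $L(\cQ)$. The query is \emph{homomorphism-closed} if it stays true when facts are added and values are renamed or identified. This class contains all unions of conjunctive queries and all Datalog queries. A conjunctive query is \emph{hierarchical} if, for any two variables, the sets of atoms containing them are nested or disjoint. \textbf{Our first contribution} is the following characterization. It does not assume that $\cQ$ is first-order definable, or even computable.

\begin{theorem}\label{thm:logic}
For a homomorphism-closed query $\cQ$, the following are equivalent.
\begin{enumerate}[(1)]
\item $\cQ$ is a finite union of hierarchical conjunctive queries.
\item $L(\cQ)$ is accepted by a semialgebraic transformer with unique hard attention and no positional encoding.
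\item $L(\cQ)$ is accepted by a semialgebraic transformer.
\item $L(\cQ)$ is accepted by a rounded softmax transformer with constant $L,H,d,e$ and $p=O(\log n)$.
\item $L(\cQ)$ is accepted by a rounded transformer with constant $L,H,d$ and $ep=n^{o(1)}$.
\end{enumerate}
If these conditions fail, every rounded transformer for $L(\cQ)$ with constant $H,d$ and polylogarithmic $ep$ has $\Omega(\log\log n)$ layers.
\end{theorem}

The conditions fail for directed and undirected reachability, triangle detection and non-bipartiteness. They also fail for
\begin{equation}\label{eq:set}
\exists x\,\exists y\;\; S(x)\wedge R(x,y)\wedge T(y),
\end{equation}
which an unmasked transformer answers with two layers (Example~\ref{ex:split}). So one fixed first-order sentence separates encoders from decoders of every constant depth. Theorem~\ref{thm:logic} does not subsume \cite{CPW24}, which permits larger keys. Hierarchical queries are familiar from probabilistic databases \cite{DS07}, and from query evaluation under updates, where the lower bounds of \cite{BKS17} are conditional.

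\paragraph{Connection to the Match3 conjecture.}
Sanford, Hsu and Telgarsky \cite{SHT23} ask a transformer to decide, at each position, whether its number belongs to a triple with sum zero. They conjecture that this requires polynomial width, depth, dimension or precision. We know of earlier lower bounds only for one layer \cite{SHT23,Strassen25}. \textbf{Our second contribution} is a lower bound for many layers under masking. We ask only for the answer at the last position, which sees the whole input:
\[
\Match:=\{(z_1,\dots,z_n)\in\Z^+\mid z_i+z_j+z_n=0\text{ for some }i,j\}.
\]

\begin{theorem}\label{thm:match}
No semialgebraic transformer accepts $\Match$. Every rounded transformer that accepts $\Match$ satisfies $d^3HL\log(ep\log n)=\Omega(\log n)$.
\end{theorem}

\textbf{Our third contribution} is a polynomial bound for inputs with weights. Let $\WMatch$ consist of the sequences $(z_1,y_1),\dots,(z_n,y_n)$ over $\Q^2$ with
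\[
\sum_{i<j<n,\ z_i+z_j+z_n=0} y_iy_j>y_n .
\]
Similarly, for a conjunctive query $\varphi$, the language $\Sum(\varphi)$ compares the total weight of the matches of $\varphi$ with a threshold stored in the last token.

\begin{theorem}\label{thm:weights}
Let $\varphi$ be a conjunctive query in which no relation symbol occurs twice. If $\varphi$ is hierarchical, then a semialgebraic transformer accepts $\Sum(\varphi)$. Otherwise, every definable transformer for $\Sum(\varphi)$ satisfies $LH(d+e)=\Omega(n^{1/3})$. The same lower bound holds for $\WMatch$.
\end{theorem}

\paragraph{Technical challenges.}
The hard inputs for \eqref{eq:set} list a large family of sets, then a small set $B$, and finally the name of one member of the family, which is to be intersected with $B$. This is P\u{a}tra\c{s}cu's multiphase problem \cite{Pat10}, for which a polynomial cell-probe lower bound is open \cite{Ko26}. The difficulty is that the tokens of $B$ can read the family before they are queried.

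We use the geometry of attention. A block of $m$ positions can be replaced by $m^{O(d^2)}$ short \emph{summaries}, each valid on a simplicial cone of query vectors. To handle softmax we discard low scores and approximate the exponential on the remaining ones, as in the algorithms of Gupta et al.~\cite{GHSXY25}, and we use a barycentric spanner \cite{AK04}. The additional point is that the validity of a summary can be checked without seeing the block. Summaries thus act as certificates, in the spirit of \cite{PTW10,WY14}. We combine them with the richness argument for lopsided disjointness \cite{MNSW98}, and with pointer chasing \cite{NW93} through shrinking epochs \cite{FS89}.

Next, one of these two problems must be found inside every query that violates (1). The case distinction follows the edge iteration and dissociation of Amarilli and Ceylan \cite{AC22}, who treat probabilistic databases of arity two. We give a splitting rule for all arities and show that it leads to hierarchical databases.

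For Theorem~\ref{thm:weights} we differentiate with respect to $B$ and count dimensions. Derivatives have been used for communication lower bounds since Abelson \cite{Abe80}. Here only an accept bit is available, and the computation may be singular at the decision boundary. A variational argument deals with both problems.

\paragraph{Notation.}
We write $[m]=\{1,\dots,m\}$ and $|\cdot|$ for the Euclidean norm. The set of non-empty sequences over $\Sigma$ is $\Sigma^+$. The input length is always $n$.

\section{Masked transformers and their languages}\label{sec:prelims}

The input is a sequence $a_1,\dots,a_n$ of \emph{tokens} from $\Q^s$, with $s$ fixed. It is \emph{small} if all entries are integers of absolute value at most $n$.

\paragraph{Layers.}
The \emph{record} of position $i$ after $\ell$ layers consists of $i$, $a_i$, and the outputs at $i$ of all heads in the first $\ell$ layers. A head in layer $\ell+1$ computes from this record a query vector $q_i\in\R^d$, a key $k_i\in\R^d$ and a value $v_i\in\R^e$. Its output at $i$ is a weighted mean of $v_1,\dots,v_i$, determined by the \emph{scores} $\ip{q_i}{k_j}$.
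\begin{itemize}
\item A \emph{softmax} head uses weights proportional to $\exp\ip{q_i}{k_j}$.
\item An \emph{average hard} head averages over the positions of maximal score.
\item A \emph{unique hard} head selects the leftmost, or the rightmost, such position.
\end{itemize}
Acceptance is a predicate on the record of position $n$ after $L$ layers. This predicate and the maps producing $q_i,k_i,v_i$ are the \emph{local maps}. They absorb embeddings, residual connections, normalization and feed-forward networks.

\paragraph{Semialgebraic transformers.}
Here $L,H,d,e$ are constants and all heads are hard. The local maps are fixed semialgebraic maps with real coefficients. They access the position only through a vector $\pi(i,n)$ of constant dimension, where $\pi$ is an arbitrary real-valued function. This covers the masked model of \cite{BKLZ24}, read in mirror image. That model adds a marker token and excludes $j=i$ from the attention. Neither convention affects our lower bounds.

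\paragraph{Rounded transformers.}
Here the parameters $L,H,d,e,p\ge1$ and the local maps may depend on $n$. The local maps are arbitrary, except that values lie in $[-1,1]^e$. In particular, keys and query vectors may have any size and precision. In a \emph{run}, each head output is replaced by some point of $(2^{-p}\Z\cap[-1,1])^e$ within $2^{-p}$ of it in every coordinate. The transformer accepts a language if every run on every small input gives the right answer.

\begin{remark}\label{rem:margin}
This model includes exact softmax transformers of constant size with a margin. Suppose that the local maps are bounded by $\Lambda$ and $\Lambda$-Lipschitz in the head outputs. Suppose also that the answer is the sign of such a map, of absolute value at least $1/\Lambda$ on small inputs. Each layer amplifies errors by a factor $\Lambda^{O(1)}$. After rescaling the values, precision $p=O(\log\Lambda)$ therefore suffices. Thus Theorems~\ref{thm:logic} and~\ref{thm:match} apply whenever $\log\Lambda=n^{o(1)}$.
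\end{remark}

\paragraph{Definable transformers.}
Here arithmetic is exact and all parameters may depend on $n$. For each $n$ and each position, the local maps are definable, with real parameters, in a fixed o-minimal expansion of the real exponential field. This allows networks of any size with ReLU, sigmoid, GELU, gating and layer normalization \cite{Wil96,Spe99}. Some restriction is needed: with exact arithmetic and arbitrary local maps, one averaging head can transmit the whole input.

\paragraph{Languages of queries.}
Fix a finite relational schema. A \emph{database} is a finite set of facts, such as $R(a,b)$, whose arguments are rational \emph{values}. A homomorphism $D\to D'$ is a map on values that sends facts of $D$ to facts of $D'$. A query $\cQ$ is a set of databases. It is homomorphism-closed if $D\in\cQ$ and $D\to D'$ imply $D'\in\cQ$. A conjunctive query is an existentially quantified conjunction of relational atoms without constants.

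A fact is encoded by the token that lists the index of its relation and its arguments, padded with zeros. We consider only sequences of such tokens. The language $L(\cQ)$ contains those whose set of facts lies in $\cQ$.

For $\Sum(\varphi)$, each token also carries a weight and a threshold. A \emph{match} of a set of atoms picks a position for each atom so that a single assignment sends every atom to the fact at its position. The weight of a match is the product of the weights at these positions. A sequence lies in $\Sum(\varphi)$ if the total weight of the matches of $\varphi$ exceeds the threshold of the last token.

\section{Masked transformers and certificates}\label{sec:cert}

In this section we fix a semialgebraic or rounded transformer, the language it accepts, and a length $n$. All inputs are small. In the rounded case we fix the rounding at positions $1,\dots,n-1$ to be to the nearest grid point, with ties rounded down. The keys and values of a prefix then depend only on that prefix.

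We proceed in three steps. Step~I compresses a block of positions for one head. Step~II uses this to simulate the last position. Step~III exhibits two problems that no such simulation solves.

\paragraph{Step I: Summaries of a block.}
Consider a head and a block of $m$ consecutive positions, with keys $k_1,\dots,k_m$ and values $v_1,\dots,v_m$. In the rounded case put $\delta=2^{-p-3}$. A \emph{contribution} of the block to a query vector $q$ is the following information.
\begin{itemize}
\item For a hard head, it is the maximal score in the block, the number of positions attaining it, and the output of the head on the block alone. In the rounded case this output may be off by $\delta$ in each coordinate.
\item For a softmax head, it is a vector within $\delta\sum_j\exp\ip{q}{k_j}$ of $\sum_j\exp\ip{q}{k_j}\,(v_j,1)$ in each coordinate.
\end{itemize}
A contribution can be \emph{merged} with the exact scores and values of the other positions. In the semialgebraic case this gives the exact output. In the rounded case it gives the output up to $4\delta=2^{-p-1}$. Indeed, the numerator and denominator of a softmax each change by at most $\delta$ times the denominator, so the quotient changes by at most $2\delta/(1-\delta)$. The nearest grid point in $[-1,1]^e$ is then a legal rounding.

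A \emph{summary} is a partial map that assigns a contribution to each $q$ in its domain.

\begin{lemma}\label{lem:summary}
For every head and block of $m$ positions there are at most $(2dm)^{6d^2}$ summaries whose domains cover $\R^d$, with the following properties. In the semialgebraic case, each is obtained from one fixed semialgebraic partial map by substituting $O(1)$ real parameters. In the rounded case, each is determined by $O(d^2)$ keys of the block and $e\,(p+\log n)^{O(d)}$ further bits.
\end{lemma}

\begin{proof}
Put $\tau=\ln(3n/\delta)$ in the rounded case and $\tau=1$ otherwise. On pairs $(q,z)\in\R^{d+1}$ consider the $d+1$ coordinate forms and the linear forms
\[
\ip{q}{k_i-k_j},\qquad \ip{q}{k_i-k_j}-\tau z\qquad(i,j\in[m]).
\]
There are at most $(2dm)^2$ forms. A \emph{ray} is a unit vector on which $d$ linearly independent forms vanish, so there are at most $(2dm)^{2d+1}$ rays. Take a set of at most $d+1$ rays on which no form takes both a positive and a negative value. We call the set of its strictly positive combinations a \emph{cone}. Every form has constant sign on a cone. There are at most $(2dm)^{(2d+1)(d+1)}\le(2dm)^{6d^2}$ cones, each determined by $O(d^2)$ keys and $d^{O(1)}$ bits.

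Every point $y=(q,1)$ lies in a cone. To see this, impose $f\ge0$ for each form with $f(y)\ge0$, and $f\le0$ for each form with $f(y)\le0$. The solution set is polyhedral and lies in an orthant, so it is generated by its extreme rays. These are rays in our sense, and by Carath\'eodory's theorem $y$ is a strictly positive combination of at most $d+1$ of them \cite{Sch86}.

We build one summary for each cone that meets $z=1$. Its domain is the set of $q$ with $(q,1)$ in the cone. The set of maximizers of the score is constant on the domain. Let $j_0$ be one of them. For a hard head we store $k_{j_0}$, the number of maximizers and the output of the block, rounded if required. This finishes the hard case.

For a softmax head, the set $J=\{j\mid\ip{q}{k_{j_0}-k_j}\le\tau\}$ is also constant on the domain. Among the vectors $k_j-k_{j_0}$ with $j\in J$, choose a basis $b_1,\dots,b_r$ of their span with maximal volume. By Cramer's rule, $k_j-k_{j_0}=\sum_t\lambda_{jt}b_t$ with $|\lambda_{jt}|\le1$ for all $j\in J$. The numbers $\xi_t=\ip{q}{b_t}$ lie in $[-\tau,0]$. With $g=\lceil8\tau\rceil$, define
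\[
P(\xi)=\sum_{j\in J}(v_j,1)\sum_{i=0}^{g}\frac1{i!}\Bigl(\sum_t\lambda_{jt}\xi_t\Bigr)^i .
\]
We compare this with $\sum_j\exp\ip{q}{k_j-k_{j_0}}\,(v_j,1)$. The terms outside $J$ contribute at most $m\exp(-\tau)\le\delta/3$. The exponents inside $J$ lie in $[-\tau,0]$, where the Taylor remainder is at most $\tau^{g+1}/(g+1)!\le\exp(-\tau)$. This costs another $\delta/3$.

The polynomial $P$ has at most $(g+1)^d$ monomials, and its coefficients are bounded by $m$. Round them to multiples of $\delta/(3(g+1)^d\tau^g)$. This costs a last $\delta/3$ and yields a polynomial $\hat P$ with a description of $e\,(p+\log n)^{O(d)}$ bits. The summary stores $k_{j_0},b_1,\dots,b_r$ and $\hat P$, and returns $\exp\ip{q}{k_{j_0}}\,\hat P(\xi)$. Its error is at most $\delta\exp\ip{q}{k_{j_0}}$, as required.
\end{proof}

From now on, a summary for a head means one that Lemma~\ref{lem:summary} provides for some block of some input of length $n$.

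\paragraph{Step II: Simulating the last position.}
A \emph{certificate} $\gamma$ of length $\ell\le L$ gives, for each layer $i\le\ell$, a \emph{cut} $t_i\in[n-2]$ and one summary per head. Let $u$ be a prefix whose length is at least every cut.

Given a token $a$, we simulate position $n$ for $\ell$ layers, starting from the record $(n,a)$. In layer $i$, each head computes its query vector from the current record. If this vector is outside the domain of the summary, the simulation aborts. Otherwise we merge the contribution of the summary with positions $1,\dots,t_i$ of $u$ and with position $n$, and round if required. The summary thus stands for positions $t_i+1,\dots,n-1$.

Let $\dom(\gamma)$ be the set of tokens on which the simulation does not abort. If $\ell=L$, the acceptance predicate divides it into $\acc(\gamma)$ and $\rej(\gamma)$. The sets $\dom(\gamma)$, $\acc(\gamma)$ and $\rej(\gamma)$, over all certificates with cuts at most $|u|$, are the \emph{$u$-classes}. They do not depend on what follows $u$.

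A certificate is \emph{sound} for a sequence $w$ of length $n-1$ if the summaries of each layer $i$ belong to the block $t_i+1,\dots,n-1$ of $w$. Its simulation then uses prefixes of $w$. Put
\[
M(m)=(2dm)^{6d^2H}.
\]

\begin{proposition}\label{prop:cert}
Let $\gamma$ be a sound certificate for $w$, of length $\ell$.
\begin{enumerate}[(a)]
\item If $\ell<L$ and $t\in[n-2]$, then $\dom(\gamma)$ is covered by the domains of at most $M(n-1-t)$ sound extensions of $\gamma$ by one layer with cut $t$. If $u$ is a non-empty prefix of $w$ that contains all cuts of $\gamma$, then these domains are $u$-classes, even when $t>|u|$.
\item If $\ell=L$, then $wa$ is in the language for $a\in\acc(\gamma)$ and outside it for $a\in\rej(\gamma)$.
\end{enumerate}
Moreover, there is an integer $b$ such that every $u$ has at most $2^b$ classes. We have $b=O(\log n)$ in the semialgebraic case, and in the rounded case
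\begin{equation}\label{eq:b}
\log b=O\bigl(d\log(p+\log n)+\log(eHL)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
For (a), apply Lemma~\ref{lem:summary} to each head of layer $\ell+1$ and take all combinations. Whether the simulation aborts in this layer does not depend on its cut. Replacing $t$ by $1$ therefore leaves the domain unchanged, so the domain is a $u$-class. For (b), a sound simulation that does not abort is the computation on $wa$, or a legal run on $wa$.

We now count classes. In the rounded case, a key is determined by a record, which has $O(\log n+LHep)$ bits. Lemma~\ref{lem:summary} then bounds the length of the description of a certificate and gives \eqref{eq:b}.

In the semialgebraic case, fix $u$, the length and the cuts. There are $n^{O(1)}$ choices for the last two. The summaries of $\gamma$ are given by a real vector $\theta$ of constant dimension. Apply Lemma~\ref{lem:summary} also to the blocks $1,\dots,t_i$ of $u$. This gives $n^{O(1)}$ ways $\sigma$ of choosing one summary per head.

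Now $a\in\dom(\gamma)$ if and only if, for some $\sigma$, the simulation that uses $\sigma$ for these blocks stays within the domains of both $\sigma$ and $\theta$. This is a semialgebraic condition on $(\theta,\sigma,a,\pi(n,n))$ that does not depend on $n$. The same holds for $\acc$ and $\rej$. There are $n^{O(1)}$ pairs $(\sigma,a)$, so the class is determined by the signs at $\theta$ of $n^{O(1)}$ polynomials of bounded degree. Finally, $N$ polynomials of bounded degree in a bounded number of variables have $N^{O(1)}$ sign patterns \cite{PR93}.
\end{proof}

\paragraph{Step III: Two hard problems.}
Fix an integer $c\ge1$. The language \emph{contains $(m,r)$-lookup} if there are a non-empty prefix $u$, blocks $w_B$ of length $cm$ for $B\subseteq[m]$, and tokens $a_x$ for $x\in[m]^r$ with the following property. Each $u\,w_B\,a_x$ is a small input of length $n$, and it lies in the language if and only if some entry of $x$ belongs to $B$.

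\begin{lemma}\label{lem:lookup}
If $r\ge24d^2HL$, $m\ge2dc$ and $m>4(b+1)^2$, then the language does not contain $(m,r)$-lookup.
\end{lemma}

\begin{proof}
Suppose it does. For a $u$-class $X$, let $V(X)\subseteq[m]$ be the set of entries of the tuples $x$ with $a_x\in X$.

Let $|B|\le m/2$. Apply Proposition~\ref{prop:cert}(a) $L$ times with cut $|u|$. All tokens are then covered by at most $M(cm)^L\le m^{r/2}$ certificates of length $L$ that are sound for $u\,w_B$. At least $(m/2)^r$ tuples avoid $B$. By (b), one of these certificates has a class $X=\rej(\gamma)$ that contains $a_x$ for at least $(\sqrt m/2)^r$ tuples $x$. Hence $|V(X)|\ge\sqrt m/2$. Again by (b), $V(X)\cap B=\emptyset$.

A fixed set of at least $\sqrt m/2$ elements is avoided by at most a fraction $2^{-\sqrt m/2}$ of all sets $B$. At least half of all sets have $|B|\le m/2$. Thus $1/2\le2^{b-\sqrt m/2}$, contrary to the choice of $m$.
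\end{proof}

For the second problem let $h=L+1$, $n_0=2$ and $M_1=2$, and define
\begin{equation}\label{eq:sizes}
n_j=M_j\,n_{j-1}(b+n_{j-1}),\qquad M_{j+1}=M\bigl(c(n_1+\dots+n_j)\bigr).
\end{equation}
The language \emph{contains pointer chasing} if there are a non-empty prefix $u$, blocks $w_j(f)$ of length $cn_j$ for all $j\in[h]$ and $f\colon[n_j]\to[n_{j-1}]$, and tokens $a_x$ for $x\in[n_h]$ with the following property. Each
\[
u\;w_h(f_h)\cdots w_1(f_1)\;a_x
\]
is a small input of length $n$, and it lies in the language if and only if $f_1(\cdots f_h(x)\cdots)=1$.

\begin{lemma}\label{lem:pointer}
The language does not contain pointer chasing.
\end{lemma}

\begin{proof}
Suppose it does. Let $u_j=u\,w_h(f_h)\cdots w_{j+1}(f_{j+1})$ be the prefix before block $j$. For a set $X$ of tokens put
\[
X^{(j)}=\{f_{j+1}(\cdots f_h(x)\cdots)\mid a_x\in X\}\subseteq[n_j].
\]
Both $u_j$ and $X^{(j)}$ depend only on $f_h,\dots,f_{j+1}$. We choose $f_h,\dots,f_1$ in this order so that
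\begin{equation}\label{eq:onto}
f_j(X^{(j)})=[n_{j-1}]\quad\text{for every $u_j$-class $X$ with }|X^{(j)}|\ge n_j/M_j.
\end{equation}
This is possible, since by \eqref{eq:sizes} a random $f_j$ fails with probability at most $2^bn_{j-1}\exp(-b-n_{j-1})<1$.

For $j=h,\dots,1$ we now find a certificate $\gamma_j$ of length $h-j$ that is sound for $u_0$, has cuts at most $|u_j|$, and satisfies $\dom(\gamma_j)^{(j)}=[n_j]$. The empty certificate works for $j=h$. Given $\gamma_j$ with $j\ge2$, apply Proposition~\ref{prop:cert}(a) with cut $|u_{j-1}|$. There are at most $M_j$ extensions, so one has a domain $X$ with $|X^{(j)}|\ge n_j/M_j$. Although the new cut lies beyond block $j$, the set $X$ is a $u_j$-class. By \eqref{eq:onto}, $X^{(j-1)}=[n_{j-1}]$. We take this extension as $\gamma_{j-1}$.

The certificate $\gamma_1$ has length $L$. One of the $u_1$-classes $\acc(\gamma_1)$ and $\rej(\gamma_1)$, call it $X$, has $|X^{(1)}|\ge n_1/2$. By \eqref{eq:onto}, both answers occur on $X$. This contradicts Proposition~\ref{prop:cert}(b).
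\end{proof}

\section{Masked transformers and Match3}\label{sec:match}

We now prove Theorem~\ref{thm:match}. Given $K$ and $m$, put $W=4Km$, and for $x\in[K]$ and $i\in[m]$ define
\begin{equation}\label{eq:numbers}
\alpha_{x,i}=W+(x-1)m+i,\qquad\beta_i=3W-i,\qquad\omega_x=-4W-(x-1)m .
\end{equation}
Each number is within $W/4$ of $W$, $3W$ or $-4W$. So three of them, repetitions allowed, can sum to zero only if there is one of each kind. Since $|i-i'|<m$, we have $\alpha_{x,i}+\beta_{i'}+\omega_{x'}=0$ if and only if $x=x'$ and $i=i'$.

Take $c=1$, $r=24d^2HL$ and $m=2d+4(b+1)^2$. Identify $[m]^r$ with $[K]$, where $K=m^r$. Let $u$ list $\alpha_{x,i}$ for all tuples $x$ and all entries $i$ of $x$, repeating its first token to reach length $n-m-1$. Let the $i$-th token of $w_B$ be $\beta_i$ if $i\in B$, and the first token of $u$ otherwise. Let $a_x=\omega_x$.

If $n\ge52\,r\,m^{r+1}$, these are small inputs of length $n$, and $\Match$ contains $(m,r)$-lookup. Lemma~\ref{lem:lookup} excludes this, so $\log n=O(r\log m)$. In the semialgebraic case the right-hand side is $O(\log\log n)$, a contradiction. In the rounded case we may assume $dHL\le\log n$, as the claim is trivial otherwise. Then \eqref{eq:b} gives $\log m=O(d\log(ep\log n))$, and the theorem follows. \qed

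\begin{remark}
In these inputs, every triple with sum zero contains the last token, and all sums of three numbers are smaller than $n$ in absolute value. The theorem therefore also holds for 3SUM, and for sums modulo any integer larger than $n$. The formulation in \cite{SHT23} is modular.
\end{remark}

\section{Logical languages accepted by masked transformers}\label{sec:logic}

In this section we prove Theorem~\ref{thm:logic}. The implications from (2) to (3) and from (4) to (5) are immediate. The next proposition shows that (1) implies (2) and (4). Its proof is in Appendix~\ref{app:upper}.

\begin{proposition}\label{prop:upper}
Every finite union of hierarchical conjunctive queries satisfies (2) and (4).
\end{proposition}

For the remaining implications we use a closure property. Write a database as $D=\{\alpha\}\cup E\cup Y$, where $\alpha$ is a fact. Let $G$ be a set of values that contains every value common to $\alpha$ and $Y$. The corresponding \emph{split} of $D$ is
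\[
(\{\alpha\}\cup E)\;\cup\;(E\cup Y)',
\]
where the prime replaces each value outside $G$ by a fresh copy. A query is \emph{closed under splitting} if it contains all splits of its members. Theorem~\ref{thm:logic} follows from the next two propositions.

\begin{proposition}\label{prop:hard}
If $\cQ$ is homomorphism-closed but not closed under splitting, then (3) and (5) fail, and the lower bound on $L$ in Theorem~\ref{thm:logic} holds.
\end{proposition}

\begin{proposition}\label{prop:structure}
If $\cQ$ is homomorphism-closed and closed under splitting, then it satisfies (1).
\end{proposition}

\begin{example}\label{ex:split}
Take $\alpha=S(a)$, $E=\{R(a,b)\}$, $Y=\{T(b)\}$ and $G=\emptyset$. In the split, $S$ and $T$ lie in different components. So neither \eqref{eq:set} nor reachability from $S$ to $T$ is closed under splitting. A triangle splits into a path of four edges, which handles triangle detection and non-bipartiteness. Without masking, \eqref{eq:set} needs only two layers of the lookup head of Appendix~\ref{app:upper}. Each $R$-fact looks for its $S$-fact and $T$-fact, and the last position looks for an $R$-fact that found both.
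\end{example}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Fix $D=\{\alpha\}\cup E\cup Y\in\cQ$ and $G$ such that the split is not in $\cQ$. Both $E$ and $Y$ are non-empty, since otherwise $D$ maps to its split. Call a value outside $G$ \emph{left} if it occurs in $\alpha$, \emph{right} if it occurs in $Y$, and \emph{private} otherwise. No value is both left and right.

A \emph{marked graph} $\Gamma$ is a bipartite graph with one source on the left and a set of targets on the right. We build a database $D(\Gamma)$ in which the values of $G$ are never renamed.
\begin{itemize}
\item For each edge $xy$, with $x$ on the left, take a copy of $E$. A value $a$ becomes $(a,x)$, $(a,y)$ or $(a,x,y)$ according to whether it is left, right or private.
\item Take a copy of $\alpha$ at the source, and a copy of $Y$ at each target, renamed in the same way.
\end{itemize}
A homomorphism of marked graphs induces a homomorphism of databases.

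For odd $\ell$, let $P_\ell$ be the path of length $\ell$ from a source to a target. Let $P_\infty$ consist of two disjoint edges, one with the source and one with a target. Then $D(P_1)$ is isomorphic to $D$, and $D(P_\infty)$ is isomorphic to the split.

If no target is reachable in $\Gamma$, then $\Gamma\to P_\infty$ and so $D(\Gamma)\notin\cQ$. If the nearest target has distance $\ell$, then $P_\ell\to\Gamma\to P_\ell$. For the second map, send vertices at distance $i\le\ell$ to vertex $i$ of the path, and all others to vertex $\ell-1$ or $\ell$ according to their side. Also $P_{\ell+2}\to P_\ell$. Let $\rho=\sup\{\ell\mid D(P_\ell)\in\cQ\}$, which is odd or infinite. We conclude that
\[
D(\Gamma)\in\cQ\iff\text{some path of length at most $\rho$ joins the source to a target.}
\]

Suppose $\rho$ is finite. Take left vertices $x\in[m]^r$ and right vertices $i\in[m]$, and join each tuple to its entries. Attach to each $i$ a new path of length $\rho-1$, ending in a right vertex $i^*$. Add one isolated right vertex. Let $u$ list the copies of $E$. For each $i$, let $w_B$ list the copy of $Y$ at $i^*$ if $i\in B$, and at the isolated vertex otherwise. Let $a_x$ be the copy of $\alpha$ at $x$. This is $(m,r)$-lookup with $c=|Y|$. We choose $r$ and $m$ minimal subject to the hypotheses of Lemma~\ref{lem:lookup}.

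Suppose $\rho=\infty$. Take left vertices $(j,x)$ for $0\le j\le h$ and $x\in[n_j]$. For $j\ge1$, join $(j,x)$ to $(j-1,f_j(x))$ through a new right vertex. Attach a single target to $(0,1)$. Let $u$ list the copy of $E$ for this last edge and the copy of $Y$. Let $w_j(f_j)$ list the copies of $E$ between levels $j$ and $j-1$. Let $a_x$ be the copy of $\alpha$ at $(h,x)$. The graph consists of two trees, rooted at $(0,1)$ and $(0,2)$. So this is pointer chasing with $c=2|E|$.

It remains to check that the instances fit into small inputs of length $n$. Under (3) or (5) we have $b=n^{o(1)}$, and both instances have size $b^{O(1)}$. Now let $H,d$ be constant, $ep$ polylogarithmic and $L\le\varepsilon\log\log n$. Then $\log b=O(\log\log n)$, and the logarithm of the size of either instance is at most $2^{O(L)}\log b$. For small $\varepsilon$ the size is again $n^{o(1)}$.

For large $n$ we can thus name all values that may occur by distinct numbers in $[n]$, and pad $u$ by repeating a fact. This contradicts Lemma~\ref{lem:lookup} or Lemma~\ref{lem:pointer}.
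\end{proof}

For Proposition~\ref{prop:structure} we must split every database into a hierarchical one. Splits can enlarge a database, so their order matters. We work relative to a finite set $C$ of values that are treated as constants.

Let $\at(a)$ be the set of facts that contain $a$. A database is \emph{$C$-hierarchical} if the sets $\at(a)$ with $a\notin C$ are pairwise nested or disjoint. Its \emph{$C$-width} is the largest number of argument places of one fact that hold values outside $C$. We write $D\oplus_CD'$ for the union of $D$ and $D'$ after their values outside $C$ have been renamed apart.

Fix $\cQ$ as in Proposition~\ref{prop:structure}. We write $D\leadsto_CD'$ if
\begin{enumerate}[(i)]
\item some homomorphism $D'\to D$ fixes $C$ and sends no other value into $C$, and
\item for every database $Z$, if $Z\oplus_CD\in\cQ$ then $Z\oplus_CD'\in\cQ$.
\end{enumerate}
This relation is reflexive and transitive, is compatible with $\oplus_C$, and does not increase the $C$-width. Moreover, $\leadsto_{C\cup\{a\}}$ implies $\leadsto_C$ for $a\notin C$, because $Z$ may be renamed so as to avoid $a$.

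\begin{lemma}\label{lem:unfold}
For all $C$ and $D$ there is a $C$-hierarchical $D'$ with $D\leadsto_CD'$.
\end{lemma}

\begin{proof}
We use lexicographic induction on the $C$-width of $D$ and its number of values outside $C$. If there is no such value, take $D'=D$. Otherwise pick one, say $a$, and put $C'=C\cup\{a\}$. By induction, $D\leadsto_{C'}D_1$ for some $C'$-hierarchical $D_1$. Hence $D\leadsto_CD_1$.

Call a database \emph{rooted} if all its values lie in $C$, or if some value outside $C$ occurs in all its facts. We claim that every $C'$-hierarchical $F$ satisfies
\[
F\leadsto_CF_1\oplus_C\dots\oplus_CF_r
\]
for some rooted subsets $F_i$ of $F$. We use induction on $|F|$. If all facts contain $a$, then $F$ is rooted. Otherwise let $\alpha\in F$ be a fact without $a$. If all values of $\alpha$ lie in $C$, put $F_1=\{\alpha\}$. If not, put $F_1=\at(x)$, where $x\notin C'$ is a value of $\alpha$ with $\at(x)$ largest.

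In both cases $F_1$ is rooted and shares only values from $C'$ with $Y=F\setminus F_1$. Indeed, in the second case a shared value $y\notin C'$ would satisfy $\at(y)\supsetneq\at(x)\ni\alpha$, against the choice of $x$. As $\alpha$ avoids $a$, the values common to $\alpha$ and $Y$ lie in $C$.

Now let $Z$ share only values from $C$ with $F$. Split $Z\cup F$ with $E=Z\cup(F_1\setminus\{\alpha\})$, and let $G$ consist of $C$ and the values of $Z$. The result is $Z\oplus_CF_1\oplus_C(F\setminus\{\alpha\})$. Therefore
\[
F\leadsto_CF_1\oplus_C(F\setminus\{\alpha\}).
\]
Since $F\setminus\{\alpha\}$ is still $C'$-hierarchical, the claim follows.

Apply the claim to $D_1$. A piece with all values in $C$ is $C$-hierarchical. Consider a piece $F_i$ whose facts all contain some $x\notin C$. Its $(C\cup\{x\})$-width is smaller than the $C$-width of $D$. By induction, $F_i\leadsto_{C\cup\{x\}}F_i'$ for some $(C\cup\{x\})$-hierarchical $F_i'$. By (i), all facts of $F_i'$ contain $x$, so $F_i'$ is $C$-hierarchical. Finally, $\oplus_C$ preserves this property.
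\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
Apply Lemma~\ref{lem:unfold} with $C=\emptyset$, and take $Z=\emptyset$ in (ii). Every $D\in\cQ$ then receives a homomorphism from a hierarchical member of $\cQ$. Reading values as variables, $\cQ$ is a union of hierarchical conjunctive queries.

To see that finitely many suffice, call two databases \emph{$C$-equivalent} if there are homomorphisms in both directions that fix $C$. We show by induction on $w$ that, for each $C$, the $C$-hierarchical databases of $C$-width at most $w$ fall into finitely many classes. There are only finitely many facts over $C$, which settles $w=0$.

In general, such a database is the $\oplus_C$-sum of its facts over $C$ and of its maximal sets $\at(x)$ with $x\notin C$. After renaming $x$ to a fixed $x_0\notin C$, each of these sets is $(C\cup\{x_0\})$-hierarchical of width less than $w$. So they fall into finitely many classes. The class of the whole database is determined by its facts over $C$ and by which of these classes occur. Since the schema bounds the width, we are done.
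\end{proof}

\section{Masked transformers and weighted data}\label{sec:weights}

We turn to Theorem~\ref{thm:weights}. The upper bound is in Appendix~\ref{app:upper}. For the lower bound we use three standard facts about o-minimal structures \cite{vdD98}.
\begin{enumerate}[(O1)]
\item Definable maps do not increase dimension, and a definable subset of $\R^N$ of dimension less than $N$ is nowhere dense.
\item A definable map on $\R^N$ is $C^1$ outside a closed definable set of dimension less than $N$.
\item A non-empty definable set $X$ satisfies $\dim(\overline X\setminus X)<\dim X$.
\end{enumerate}
Fix a definable transformer and a length $n$. Put
\[
t=LH(d+e+1),\qquad m=2t,\qquad K=(m+1)^2 .
\]
We consider inputs with three parts. The prefix depends only on a matrix $A\in\Q^{K\times m}$, with rows $A_x$. It is followed by a block of $m$ tokens, of which the $i$-th is fixed except for one entry $B_i$. The last token is determined by an index $x\in[K]$, except for one entry $\theta$. The transformer is defined on these inputs for all real $B$ and $\theta$.

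\begin{proposition}\label{prop:weights}
There are $x$ and rational $A,B,\theta$ on which the transformer does not correctly decide whether $\ip{A_x}{B}>\theta$.
\end{proposition}

Let us first deduce the lower bounds. For $\WMatch$, use \eqref{eq:numbers} with prefix tokens $(\alpha_{x,i},A_{x,i})$, block tokens $(\beta_i,B_i)$ and last token $(\omega_x,\theta)$.

If $\varphi$ is not hierarchical, it has two variables $y,y'$ and three atoms: $S$ contains $y$ but not $y'$, $R$ contains both, and $T$ contains $y'$ but not $y$. Consider the assignments that send $y$ to $x\in[K]$, $y'$ to $i\in[m]$, and all other variables to $0$. The prefix lists once each resulting instance of each atom other than $S$ and $T$. The instances of $R$ have weight $A_{x,i}$, and the others have weight $1$. The block lists the instances of $T$ with weights $B_i$. The last token is the instance of $S$ for $x$, with weight $1$ and threshold $\theta$.

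In both cases the total weight is $\ip{A_x}{B}$, and we use $O(Km)=O(t^3)$ tokens. The prefix can be padded with tokens of weight zero. Proposition~\ref{prop:weights} thus forces $n=O(t^3)$, as claimed.

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
Suppose the transformer is always correct.

\emph{Choosing the matrix.}
Let $U\in\R^g$ list the keys and values of the block for all heads, so $g\le mt$. A \emph{probe} for a head is one of the following maps of $U$, padded with zeros to $e+1$ coordinates:
\[
\sum_{j\in[m]}\exp\ip{q}{k_j}\,(v_j,1),\qquad\sum_{j\in I}v_j,\qquad\bigl(\ip{q}{k_j},\ip{q}{k_{j'}}\bigr).
\]
Here $q\in\R^d$, $I\subseteq[m]$ and $j,j'\in[m]$ are parameters. A \emph{test} $\Phi\colon\R^g\to\R^{LH(e+1)}$ consists of one probe per head. Its derivative is written $\Phi'$.

Let $\mathcal S$ be the set of $K\times m$ matrices whose rows have the form $\lambda_x^\top\Phi_x'(U)\,J$. The test $\Phi_x$ and the vector $\lambda_x$ may depend on the row, whereas $U\in\R^g$ and $J\in\R^{g\times m}$ are shared. Apart from finitely many discrete choices, the number of real parameters is at most
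\[
Kt+g(m+1)\le Kt+tm(m+1)<2Kt=Km .
\]
By (O1), $\mathcal S$ is nowhere dense. Fix a rational $A$ and $\varepsilon>0$ such that every matrix in $\mathcal S$ differs from $A$ by at least $\varepsilon$ in the norm of some row.

\emph{Choosing the row.}
Because of masking, $U=U(B)$ is now a definable function of $B$ alone. By (O2) it is $C^1$ on some open ball. For each $B$ in this ball there is an $x$ with
\begin{equation}\label{eq:far}
\bigl|A_x-\lambda^\top(\Phi\circ U)'(B)\bigr|\ge\varepsilon\qquad\text{for all tests $\Phi$ and all $\lambda$}.
\end{equation}
Otherwise $U(B)$ and $J=U'(B)$ would give a matrix in $\mathcal S$ that is too close to $A$. For each $x$, condition \eqref{eq:far} defines a relatively closed subset of the ball. One of these finitely many sets has interior. Fix $x$ and an open ball $O$ on which \eqref{eq:far} holds.

\emph{Moving without changing a test.}
Let $\Phi$ be a test, and suppose the closed ball of radius $\eta$ around $B_0$ lies in $O$. We claim that this closed ball contains a point $B^*$ with
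\begin{equation}\label{eq:slide}
\Phi(U(B^*))=\Phi(U(B_0))\qquad\text{and}\qquad\ip{A_x}{B^*-B_0}\ge\varepsilon\eta/2 .
\end{equation}
For $\mu>0$, let $B_\mu$ maximize, over the closed ball, the function
\[
\ip{A_x}{B-B_0}-\frac{\varepsilon}{2\eta}|B-B_0|^2-\mu\,|\Phi(U(B))-\Phi(U(B_0))|^2 .
\]
If $B_\mu$ were interior, the gradient would vanish there. This would give $A_x-\lambda^\top(\Phi\circ U)'(B_\mu)=(\varepsilon/\eta)(B_\mu-B_0)$ for some $\lambda$, contrary to \eqref{eq:far}. So $|B_\mu-B_0|=\eta$. The function vanishes at $B_0$, and hence
\[
\ip{A_x}{B_\mu-B_0}\ge\varepsilon\eta/2+\mu\,|\Phi(U(B_\mu))-\Phi(U(B_0))|^2 .
\]
The left-hand side is bounded. Any limit point of $B_\mu$ as $\mu\to\infty$ therefore satisfies \eqref{eq:slide}.

\emph{Crossing the decision boundary.}
Let $\Pi\subseteq\R^{m+1}$ be the hyperplane $\theta=\ip{A_x}{B}$. The \emph{pattern} of $(B,\theta)$ consists of the answer and, for each head, the signs of all differences of two scores at the last position. It is a definable function with finite range. By (O2), the points outside $\Pi$ at which it is not locally constant form a set of dimension at most $m$. By (O3), the closure of this set meets $\Pi$ in dimension less than $m$.

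So there is a ball $N$, centered at a point of $\Pi$ above some $B_0\in O$, such that the pattern is constant on each of the two halves of $N\setminus\Pi$. Both halves contain rational points, so their answers differ. Put $\theta=\ip{A_x}{B_0}+\varepsilon\eta/4$. Take $\eta$ so small that $B\in O$ and $(B,\theta)\in N$ whenever $|B-B_0|\le\eta$.

Let $\ell$ be the first layer in which some difference of scores has different signs on the two halves, and fix such a difference. If there is none, let $\ell=L+1$. We read off a test from the computation on $(B_0,\theta)$.
\begin{itemize}
\item A softmax head below layer $\ell$ gets the first probe, with its actual query vector.
\item A hard head below layer $\ell$ gets the second probe, where $I$ is the set of block positions it selects.
\item The head with the fixed difference gets the third probe, with its actual query vector. The probe covers those of the two compared positions that lie in the block.
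\end{itemize}
The other probes are arbitrary. Let $B^*$ satisfy \eqref{eq:slide}. Then $(B_0,\theta)$ and $(B^*,\theta)$ lie in different halves.

The two inputs have the same prefix, the same last token and the same probe values. Hard heads below layer $\ell$ select the same positions on both. By induction on the layers, the last position has the same record after $\ell-1$ layers on both inputs. If $\ell\le L$, the fixed difference then has the same value on both. If $\ell=L+1$, the answers agree. Either is a contradiction.
\end{proof}

\section{Concluding remarks}

On homomorphism-closed queries, masked transformers of constant size express exactly the finite unions of hierarchical conjunctive queries. Neither averaging, nor rounded softmax, nor positional encodings enlarge this class. For weighted queries without self-joins, the same syntactic condition separates constant from polynomial size.

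\paragraph{Limitations.}
All our lower bounds use masking. A logical characterization of all languages of hard attention transformers, as requested in \cite{BKLZ24}, remains open. So does the conjecture of \cite{SHT23}, which asks for a polynomial bound without masking and without weights. Theorems~\ref{thm:logic} and~\ref{thm:match} need small key dimension. Their softmax case requires correctness under every rounding, and so does not cover exact softmax without a margin. Theorem~\ref{thm:weights} has neither restriction, but it gives no bound on the bit length of the hard inputs.

\paragraph{Future directions.}
The true number of layers needed for \eqref{eq:set} is unknown. We also do not know how Theorem~\ref{thm:logic} extends to queries with negation, or to queries that refer to the order of positions. The latter would connect it to the temporal logics of \cite{BKLZ24,YCA24}.

\appendix

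\section{Omitted upper bounds in Sections~\ref{sec:logic} and~\ref{sec:weights}}\label{app:upper}

The constructions adapt the standard incremental evaluation of hierarchical queries (see \cite{BKS17}) to attention.

\paragraph{The lookup head.}
Suppose each position $j$ holds a bit $\beta_j$ and vectors $u_j,w_j$ of equal constant dimension, whose entries are zeros or entries of its token. Call $j\le i$ a \emph{witness} for $i$ if $\beta_j=1$ and $u_j=w_i$. The penalty
\[
P_{ij}=|w_i-u_j|^2+1-\beta_j
\]
is non-negative and vanishes exactly on witnesses. Put
\[
q_i=\lambda(w_i,1),\qquad k_j=(2u_j,\ \beta_j-|u_j|^2),\qquad v_j=(\beta_j,u_j,|u_j|^2).
\]
The score is $-\lambda P_{ij}$ up to a term that depends only on $i$. From the output, position $i$ computes the attention-weighted mean $\bar P_i$ of the penalties. With hard attention and $\lambda=1$, we have $\bar P_i=0$ if and only if there is a witness.

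For softmax take $\lambda=\ln(4n)$. On small inputs the penalties are integers. Without a witness, $\bar P_i\ge1$. With a witness,
\[
\bar P_i\le\sum_jP_{ij}\exp(-\lambda P_{ij})\le n\exp(-\lambda)=1/4 .
\]
After scaling the values into $[-1,1]$, precision $p=O(\log n)$ distinguishes these cases under every rounding.

\paragraph{The tree of a hierarchical query.}
Let $\varphi$ be hierarchical with at least one atom. The sets $\at(y)$ of its variables are nested or disjoint. So they all occur as nodes of some binary tree whose root is the set of all atoms, whose leaves are singletons, and in which each inner node $S$ is the disjoint union of its children $S_1,S_2$. Let $\kappa(S)$ be the set of variables that occur in every atom of $S$. If $y$ occurs in both children, then $\at(y)\supseteq S$ and so $y\in\kappa(S)$. Thus a match of $S_1$ and a match of $S_2$ combine to a match of $S$ if and only if they agree on $\kappa(S)$. Any single fact of a match determines its values on $\kappa(S)$.

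\begin{proof}[Proof of Proposition~\ref{prop:upper}]
For a node $S$ and an atom $\alpha\in S$, let the bit $\beta_{\alpha,S}(i)$ say that some match of $S$ within positions $1,\dots,i$ sends $\alpha$ to $i$. At a leaf this is a test on the token.

Let $\alpha\in S_1$. Then $\beta_{\alpha,S}(i)=1$ if and only if $\beta_{\alpha,S_1}(i)=1$ and there are $\alpha'\in S_2$ and $j\le i$ such that $\beta_{\alpha',S_2}(j)=1$ and the two facts agree on $\kappa(S)$. For the direction from left to right, take $j$ to be the last position used for $S_2$. This needs one lookup head for each pair $(\alpha,\alpha')$, and the case $\alpha\in S_2$ is symmetric.

We process the tree from the leaves upwards. The last position then uses a lookup to test whether some bit of the root is set anywhere. A finite union is handled in parallel. With unique hard attention all local maps are semialgebraic and ignore the position, which gives (2). With softmax every bit is computed correctly in every run, which gives (4).
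\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:weights}]
We use $\pi(i,n)=i$. We first show how to sum numbers $y_j$ over all witnesses. A leftmost lookup with $w_i=u_i$, which also returns the selected position, lets each position with $\beta_i=1$ find out whether it is the first with its vector $u_i$. Let $\chi_i\in\{0,1\}$ record this. If $i$ has any witness, then exactly one of its witnesses has $\chi_j=1$. An average hard lookup returns the means of $y_j$ and $\chi_j$ over the witnesses, and their quotient is the sum. If there is no witness, we output zero.

Since no relation symbol occurs twice in $\varphi$, each token instantiates at most one atom. Let $\Delta_S(i)$ be the total weight of the matches of $S$ whose last position is $i$. At a leaf, this is the weight of the token or zero. If token $i$ instantiates an atom of $S_1$, then
\[
\Delta_S(i)=\Delta_{S_1}(i)\cdot\sum_j\Delta_{S_2}(j),
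\]
where $j$ ranges over the earlier positions that instantiate an atom of $S_2$ and agree with $i$ on $\kappa(S)$. The case of $S_2$ is symmetric, and otherwise $\Delta_S(i)=0$. Each of these sums is a sum over witnesses. Finally, the last position sums $\Delta_S(j)$ over all $j$ for the root $S$ and compares the result with its threshold.
\end{proof}

\end{document}
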